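# Dynamical localization for the quantum kicked rotor on the $d$-dimensional torus

Claude

*Autonomous unpublished manuscript*

## Preface

A classical rotor subject to periodic kicks can gain energy diffusively. Casati, Chirikov, Izrailev and Ford [11] observed numerically that the quantum rotor does not: its kinetic energy saturates. Fishman, Grempel and Prange [17] explained this as Anderson localization in momentum space. Rotors with several degrees of freedom [16], and rotors whose kicks are modulated quasi-periodically [13], correspond in the same way to lattice models of higher dimension. The latter were used to observe the Anderson transition with cold atoms [14].

The first mathematical question about these models is whether they have a localized phase:

- *If the kicks are weak and the parameters are typical, does the kinetic energy stay bounded for all time?*

For periodic kicks on the circle the answer is yes, by a theorem of Bourgain [5]. In higher dimension there are two new difficulties.

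1. Kicks have no regularity in time, so the resonant Fourier modes are spread over the whole lattice. On a lattice of dimension two or more, even a very sparse set of them may percolate.
2. Seen from a distant mode, the operator depends on $d+1$ arbitrary phases. With periodic kicks there is only one parameter, the period, to control all of them.

This paper answers the question positively in every dimension, for any number of modulation frequencies, and for finitely differentiable kicks. The starting point is the multiscale analysis of Berti and Bolle [4] for nonlinear wave equations, in which resonances are removed through the monotone dependence of eigenvalues on one scalar parameter.

*Keywords:* kicked rotor, dynamical localization, Floquet operator, small divisors, multiscale analysis.

*MSC:* 81Q10, 82B44, 35Q41.

## 1. Introduction

### 1.1 Main result and historical context

Let $d\ge1$, $\nu\ge0$, and let $Q$ be a positive definite quadratic form on $\mathbb R^d$. We study
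$$i\partial_t\psi=Q(-i\partial_x+\xi)\psi+\sum_{k\in\mathbb Z}\delta(t-k\tau)\,V(x,\varphi+k\omega)\,\psi,\qquad x\in\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d .$$
Here $\tau>0$ is the time between kicks, $\xi\in\mathbb R^d$ is a quasi-momentum, $V$ is a real function on $\mathbb T^d\times\mathbb T^\nu$, and $\omega\in\mathbb R^\nu$ is the modulation frequency. The case $\nu=0$ is that of periodic kicks. The equation means that the state $\psi_k$ just before the $k$-th kick obeys
$$\psi_{k+1}=e^{-i\tau Q(-i\partial_x+\xi)}\,e^{-iV(\cdot,\varphi+k\omega)}\,\psi_k. \tag{1.1}$$
The associated Floquet operator on $L^2(\mathbb T^{d+\nu})$ is
$$U=e^{-i\tau Q(-i\partial_x+\xi)}\,e^{-\omega\cdot\partial_\varphi}\,e^{-iV}. \tag{1.2}$$

Our main result says:

- *For small $V$ and most $(\tau,\omega)$, the operator $U$ has pure point spectrum, and its powers are uniformly bounded on Sobolev spaces.*

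The closest earlier result is that of Bourgain [5]. It concerns $d=1$, $\nu=0$ and a small analytic kick, for most values of the coefficients of the free Hamiltonian. It builds on the work of Bourgain, Goldstein and Schlag [7] on the skew-shift. Analyticity enters through subharmonic estimates. The dimension enters because a sublinear bound on the number of bad sites prevents percolation on $\mathbb Z$.

On lattices of higher dimension, much is known when the phase is a *linear* function of the site. Analytic quasi-periodic operators were treated by Bourgain [6] and Jitomirskaya, Liu and Shi [21], using one frequency parameter or more for each lattice direction; see [10] for fixed frequencies. Monotone potentials, which include rotors with linear kinetic energy, are studied in [2, 9, 20, 23]. The phase in (1.2) is quadratic. To our knowledge, localization for (1.2) was not known in any case with $d+\nu\ge2$, nor for finitely differentiable kicks when $d+\nu=1$.

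### 1.2 Statement of the main results

Fix a compact box $\Omega\subset(0,\infty)\times\mathbb R^\nu$ with nonempty interior.

**Theorem 1.1 (Dynamical localization).** *There are $s_0\in\mathbb N$ and $c>0$, depending only on $d+\nu$, and $\kappa_0,C>0$, depending also on $Q$ and $\Omega$, with the following property. Let $\xi\in\mathbb R^d$ and $\|V\|_{C^{s_0}}\le\kappa\le\kappa_0$. Then there is a set $\mathcal G\subset\Omega$ with*
$$|\Omega\setminus\mathcal G|\le C\kappa^{c}$$
*such that, for all $(\tau,\omega)\in\mathcal G$ and all $s\ge s_0$ with $V\in C^s$:*

1. *$U$ has an orthonormal basis of eigenfunctions in $H^{s-s_0}(\mathbb T^{d+\nu})$;*
2. *$\sup_{k\in\mathbb Z}\|U^k\|_{H^\sigma\to H^\sigma}<\infty$ for $0\le\sigma\le s-s_0$.*

Write $U^k(n,n')$ for the matrix of $U^k$ in the Fourier basis. The lattice norm $|n|$ is defined in Section 1.3.

**Theorem 1.2 (Analytic kicks).** *If moreover $V$ is real analytic and $(\tau,\omega)\in\mathcal G$, the eigenfunctions can be chosen with exponentially decaying Fourier coefficients. There are $C',c'>0$ such that*
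$$\sup_{k}|U^k(n,n')|\le C'e^{-c'|n|}\qquad\text{whenever } |n|\ge2|n'|.$$

**Corollary 1.3 (Bounded energy).** *In the setting of Theorem 1.1, let $\sigma\ge0$ and $\sigma+\nu\le s-s_0$. For every $\varphi\in\mathbb T^\nu$, the solutions of (1.1) satisfy*
$$\sup_k\|\psi_k\|_{H^\sigma(\mathbb T^d)}\le C_\sigma\|\psi_0\|_{H^{\sigma+\nu}(\mathbb T^d)},$$
*with $C_\sigma$ independent of $\varphi$.*

Four remarks clarify the scope of these statements.

1. **Parameters.** For $\nu=0$ only the period varies. The flat metric $Q$, the quasi-momentum and the small kick are arbitrary and fixed. This covers $d$ identical rotors coupled through the kick.
2. **Exceptional set.** It cannot be empty in general. If $Q=|\cdot|^2$, $\xi=0$, $\nu=0$ and $\tau=2\pi$, then $U=e^{-iV}$, and the energy grows quadratically unless $V$ is constant. See [19, 12] for rational and Liouville values of $\tau/\pi$.
3. **Regularity.** Smallness is required only in $C^{s_0}$. If $V\in C^\infty$, the same set $\mathcal G$ works for all $\sigma$. Item 2 of Theorem 1.1 loses no derivatives.
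4. **Strong kicks.** Nothing is proved here for large $V$. For $d+\nu\ge3$, localization is expected to fail in that regime [13, 14].

### 1.3 Basic notation

Put $D=d+\nu$. Sites are $n=(j,\ell)\in\mathbb Z^d\times\mathbb Z^\nu$, with
$$|n|=\max\big(\sqrt{Q(j)},\,|\ell|_\infty\big),\qquad\langle n\rangle=\max(1,|n|).$$
The ball $\{n:|n-m|\le L\}$ is denoted by $\Lambda_L(m)$. For a sequence $u$ we set $\|u\|_\Lambda=\sup_{n\in\Lambda}|u(n)|$ and $\|u\|_\infty=\|u\|_{\mathbb Z^D}$. The Fourier basis vectors are $\mathbf 1_n$.

The parameter is $a=(\tau,\omega)$, and $e_0,\dots,e_\nu$ is the standard basis of $\mathbb R^{1+\nu}$. Distances between parameters, or between phases, are taken in the sup norm.

Before Section 5, the constants in $\lesssim$ and the meaning of "$N$ large" depend only on $d,\nu,Q,\Omega$. From Section 5 on they may depend on all the fixed data, including $V$, $\xi$ and, once it has been chosen, $a$.

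## 2. Strategy of proof

The multiscale analysis of [3, 4] uses two facts about finite restrictions of an operator. By covariance, translating a box amounts to changing a phase. By monotonicity, each eigenvalue crosses zero at a definite speed as a scalar parameter varies. Monotonicity replaces subharmonic estimates, so analyticity is not needed. In [4], the modes for which it fails are dealt with first and split off.

In our problem the restrictions are unitary matrices with diagonal phases
$$\theta_0+\theta'\cdot j+\tau Q(j)+\omega\cdot\ell .$$
Take $\nu=0$ and a small ball centred at a distant site $m$. When $\tau$ increases, all its eigenphases increase at a speed of order $|m|^2$. However, we need estimates for all $\theta=(\theta_0,\theta')$. A resonance can persist if $\theta$ moves with $\tau$ at a speed of order $|m|$, and then monotonicity is lost.

We restore it by imposing the resonances one at a time, from near to far. The nearer ones confine $(\theta,\tau)$ to a semi-algebraic set. For most $\tau$, the fibres of this set move with $\tau$ at a speed much smaller than $|m|$. Along that slow motion the eigenphases of the distant ball are monotone, so its resonance lowers the dimension of the set. After $D+3$ steps the set is empty.

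Consequently, among $D+3$ shells of rapidly increasing radii around any site, one contains no resonance. The use of such a hierarchy of scales to eliminate phases is due to Bourgain [6]. The slow motion lemma is a quantitative version of an argument on tame families found in [15].

Section 4 turns the free shells into a local estimate valid at all scales. Section 5 uses monotonicity again to exclude double resonances, and deduces Theorem 1.1. These two steps follow the pattern of Fröhlich–Spencer [18] and von Dreifus–Klein [25].

## 3. Functional setting

### 3.1 Matrix representation

As in [17], set $T=\tan(V/2)$, so that $e^{-iV}=(1-iT)(1+iT)^{-1}$. In the Fourier basis, $T$ is the self-adjoint convolution with matrix $\widehat T(n-n')$. Let
$$\mathfrak t(R)=\sum_{|n|>R}|\widehat T(n)| .$$

For $\theta=(\theta_0,\theta')\in\Theta:=[0,2\pi]^{1+d}$ and $z=(\theta,a)$, define
$$P_z(n)=\theta_0+\theta'\cdot j+\tau Q(j)+\omega\cdot\ell,\qquad A=A(z)=(1+iT)e^{iP_z}-(1-iT).$$
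For $n\ne n'$ we have $|A(n,n')|\le2|\widehat T(n-n')|$.

Given $\alpha\in\mathbb R$, there is $\theta\in\Theta$ such that
$$P_z(n)\equiv\alpha+\tau Q(j+\xi)+\omega\cdot\ell\pmod{2\pi}. \tag{3.1}$$
For this $\theta$, the equation $U\psi=e^{i\alpha}\psi$ reads $e^{-iV}\psi=e^{iP_z}\psi$. Multiplying by $1+iT$ gives $A\psi=0$.

The family $A(z)$ is *covariant*. For each $m$ and $\theta$ there is $\tilde\theta\in\Theta$ with $P_{\theta,a}(m+n)\equiv P_{\tilde\theta,a}(n)$ modulo $2\pi$ for all $n$. A statement proved at the origin for all $\theta$ therefore holds at every site.

For finite $\Lambda$, the restriction of $A$ factors as
$$A_\Lambda=(1-iT_\Lambda)(U_\Lambda-1),\qquad U_\Lambda=C_\Lambda e^{iP_z},\qquad C_\Lambda=(1-iT_\Lambda)^{-1}(1+iT_\Lambda).$$
The matrix $C_\Lambda$ is unitary and independent of $z$. A real number $E$ is an *eigenphase* of a unitary matrix if $e^{iE}$ is one of its eigenvalues.

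**Definition 3.1.** The set $\Lambda$ is *$\delta$-resonant* at $z$ if $U_\Lambda$ has an eigenphase in $[-\delta,\delta]$.

Suppose that $0<\delta\le1$ and that $\Lambda$ is not $\delta$-resonant. Since $\|(1-iT_\Lambda)^{-1}\|\le1$, we have $\|A_\Lambda^{-1}\|\le2/\delta$ in $\ell^2$. Hence
$$\|u\|_\Lambda\le\frac{2|\Lambda|^{1/2}}{\delta}\Big(\|Au\|_\Lambda+\max_{n\in\Lambda}\sum_{n'\notin\Lambda}|A(n,n')|\,|u(n')|\Big). \tag{3.2}$$

### 3.2 Variation of the eigenphases

The next lemma is a unitary counterpart of the eigenvalue variation lemmas in [4, Chapter 5].

**Lemma 3.2 (Monotonicity).** *Let $C$ be a unitary matrix on $\mathbb C^\Lambda$. Let $f_n$, $n\in\Lambda$, be real Lipschitz functions on a compact interval $I$, with $c_1\le f_n'\le c_2$ a.e. Then there are Lipschitz functions $E_1,\dots,E_{|\Lambda|}$ on $I$, with $c_1\le E_k'\le c_2$ a.e., such that the $e^{iE_k(\lambda)}$ are the eigenvalues of $C\,\mathrm{diag}(e^{if_n(\lambda)})$, counted with multiplicity.*

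*Proof.* If the $f_n$ are affine, Rellich's theorem [22, Chapter II, §6] gives analytic eigenphases $E_k$ and analytic unit eigenvectors $v_k$. Differentiating the eigenvalue equation yields
$$E_k'=\sum_nf_n'\,|v_k(n)|^2\in[c_1,c_2].$$
If the $f_n$ are piecewise affine, join the branches at the nodes, relabelling them and adding multiples of $2\pi$. In general, interpolate the $f_n$ on partitions of mesh tending to zero. Normalize the branches to lie in $[0,2\pi]$ at one endpoint, and apply the Arzelà–Ascoli theorem. ∎

We shall use two consequences.

- **(V1)** If all diagonal phases change by at most $\epsilon$, each eigenphase moves by at most $\epsilon$.
- **(V2)** Suppose $c_1\ge1$ or $c_2\le-1$. Then $1$ is an eigenvalue for only finitely many $\lambda\in I$. If $[-\epsilon,\epsilon]\subset I$ and there is an eigenphase in $[-\epsilon,\epsilon]$ at $\lambda=0$, then $1$ is an eigenvalue for some $|\lambda|\le\epsilon$.

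### 3.3 Slowly moving families

A set has *complexity at most $B$*, where $B\ge2$, if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$.

**Lemma 3.3 (Slow motion).** *There is $C=C(D)$ with the following property. Let $X\subset\Theta\times\Omega$ be compact, of complexity at most $B$, and let $\rho\ge1$. There is a set $\mathcal E(X,\rho)\subset\Omega$ of complexity at most $B^C$ such that, for $0<\eta<1$:*

1. *the $\eta$-neighbourhood of $\mathcal E(X,\rho)$ has measure $\lesssim B^C(\rho^{-1}+\eta)$;*
2. *if $(\theta,a)\in X$, $\operatorname{dist}(a,\mathcal E(X,\rho))\ge\eta$ and $0\le\iota\le\nu$, there is a $\rho$-Lipschitz path $\theta(\lambda)$, $|\lambda|\le\eta$, with $\theta(0)=\theta$ and $(\theta(\lambda),a+\lambda e_\iota)\in X$.*

The proof is in Appendix A, together with the facts (A1)–(A4) on semi-algebraic sets that we use.

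## 4. Multiscale analysis

### 4.1 Multiscale proposition

Let $r=D+3$. An integer $\beta\ge8$, depending only on $D$, will be fixed in (4.5). The other constants are
$$\chi=2\beta^r+1,\quad\gamma=10r\chi,\quad\mu=2(\gamma+D),\quad s_1=\chi\mu,\quad s_0=s_1+4D+3. \tag{4.1}$$
The hypothesis of Theorem 1.1 implies
$$\sum_n\langle n\rangle^{s_1}|\widehat T(n)|\le\varepsilon \tag{4.2}$$
with $\varepsilon$ a fixed multiple of $\kappa$. Thus $\mathfrak t(0)\le\varepsilon$, and $\mathfrak t(R)\le\varepsilon R^{-s_1}$ for $R\ge1$. The scales are
$$N_0=\lfloor(8\varepsilon)^{-1/\gamma}\rfloor,\qquad N_{k+1}=N_k^\chi .$$

**Definition 4.1 ($N$-resonant sites and $N$-good parameters).** A site $m$ is *$N$-resonant* at $z$ if $\Lambda_L(m)$ is $N^{-\gamma}$-resonant for some integer $0\le L\le N$.

A parameter $a$ is *$N$-good* if the following holds. For every $\theta$, every site $m$ that is not $N$-resonant at $(\theta,a)$, and every bounded $u$,
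$$|u(m)|\le N^\mu\|Au\|_{\Lambda_N(m)}+\tfrac12\|u\|_\infty. \tag{4.3}$$

**Proposition 4.2 (Multiscale).** *If $\varepsilon$ is small, there is $\mathcal G_0\subset\Omega$ with $|\Omega\setminus\mathcal G_0|\le2/N_0$ such that every $a\in\mathcal G_0$ is $N_k$-good for all $k\ge0$.*

The proof takes up Sections 4.2 and 4.3.

### 4.2 Separation properties of the resonant sites

For an integer $N$, put
$$M_i=N^{\beta^i}\quad(0\le i\le r),\qquad S_i=\{n:M_i\le|n|\le M_i^2\}\quad(1\le i\le r).$$

**Proposition 4.3 (Free shells).** *For $N$ large there is $\mathcal B_N\subset\Omega$ with $|\mathcal B_N|\le1/N$ and the following property. For all $a\in\Omega\setminus\mathcal B_N$, $\theta\in\Theta$ and $m\in\mathbb Z^D$, one of the shells $m+S_1,\dots,m+S_r$ contains no $N$-resonant site.*

Call $\Lambda_L(m)$ a *ball of level $i$* if $m\in S_i$ and $L$ is an integer in $[0,N]$. There are at most $M_i^{2D+1}$ such balls when $N$ is large.

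**Lemma 4.4 (Sign condition).** *Let $N$ be large and let $\Lambda$ be a ball of level $i$. There are $\iota\in\{0,\dots,\nu\}$ and a sign such that, for every $a$ and every $M_i^{1/4}$-Lipschitz path $\theta(\lambda)$,*
$$\pm\frac{d}{d\lambda}P_{\theta(\lambda),\,a+\lambda e_\iota}(n)\ge2\qquad\text{for all }n\in\Lambda\text{ and a.e. }\lambda .$$

*Proof.* Write $M=M_i$, so that $N\le M^{1/8}$. Let $(j_*,\ell_*)$ be the centre of $\Lambda$. The derivative equals $Q(j)$ if $\iota=0$, and $\ell_\iota$ if $\iota\ge1$, up to an error $\lesssim M^{1/4}(1+\sqrt{Q(j)})$.

If $Q(j_*)\ge M$, then $\sqrt{Q(j)}\ge\frac12M^{1/2}$ on $\Lambda$, and $\iota=0$ works.

Otherwise some component of $\ell_*$ has modulus at least $M$. Let $\iota$ be its index. On $\Lambda$, the component $\ell_\iota$ has constant sign and modulus at least $M/2$, while the error is $\lesssim M^{3/4}$. ∎

*Proof of Proposition 4.3.* By covariance we may take $m=0$. Put $\delta=N^{-\gamma}$ and $\eta=1/M_r$. By (4.1),
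$$M_r^{6r}\delta\le\eta. \tag{4.4}$$

**Step 1. Algebraic approximation.** On a ball $\Lambda$ of level $i$ we have $|P_z(n)|\lesssim M_i^4$ for all $z\in\Theta\times\Omega$. Let $g_i$ be the Taylor polynomial of $e^{iy/2}$ at $0$ of degree $M_i^5$. For real $|y|\lesssim M_i^4$ and $N$ large, $g_i$ approximates $e^{iy/2}$ within $2^{-M_i}$ in $C^1$. On this range we can therefore write
$$g_i(y)/\overline{g_i(y)}=e^{ih_i(y)},\qquad|h_i(y)-y|\le\delta,\qquad h_i'(y)\ge\tfrac12,$$
with $h_i$ real. Define
$$\widetilde U_\Lambda(z)=C_\Lambda e^{ih_i(P_z)},\qquad Z(\Lambda)=\{z\in\Theta\times\Omega:\det(\widetilde U_\Lambda(z)-1)=0\}.$$
After clearing denominators, $Z(\Lambda)$ is the zero set in $\Theta\times\Omega$ of a complex polynomial of degree at most $M_i^5|\Lambda|$. It is compact, of complexity at most $M_i^{D+6}$.

Since $h_i'\ge\frac12$, property (V2) applies to $\widetilde U_\Lambda$ along the paths of Lemma 4.4.

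**Step 2. Reduction of the dimension.** Given balls $\Lambda_1,\dots,\Lambda_r$ of levels $1,\dots,r$, set $X_0=\Theta\times\Omega$ and
$$\mathcal E_i=\mathcal E(X_{i-1},M_i^{1/4}),\qquad X_i=\{(\theta,a)\in X_{i-1}\cap Z(\Lambda_i):\operatorname{dist}(a,\mathcal E_i)\ge\eta\}.$$
Each $X_i$ is compact. The set $\mathcal E_i$ depends only on $\Lambda_1,\dots,\Lambda_{i-1}$.

Apply Lemma 3.3 and (A1) at most $r$ times. This shows that $X_i$ has complexity at most $M_i^{C_1}$. The exponent $C_1$ depends only on $D$, and not on $\beta$, because we use only $M_{i-1}\le M_i$.

We claim that $\dim X_i<\dim X_{i-1}$ whenever $X_i\ne\emptyset$. Suppose that the dimensions agree, and let $Y=X_{i-1}\setminus X_i$. Then $X_i\cap\overline Y\subset\overline Y\setminus Y$ has smaller dimension, by (A2). So there is a point $(\theta,a)\in X_i\setminus\overline Y$, and a neighbourhood of it in $X_{i-1}$ lies in $X_i$.

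Choose $\iota$ for $\Lambda_i$ as in Lemma 4.4. Lemma 3.3 gives a path in $X_{i-1}$ through $(\theta,a)$ in the direction $e_\iota$. For all small $|\lambda|$ this path lies in $X_i\subset Z(\Lambda_i)$, which contradicts (V2). The claim follows.

Since $\dim X_0=D+2$, we conclude that $X_r=\emptyset$.

**Step 3. Measure estimate.** Let $\mathcal B_N$ be the set of $a\in\Omega$ with $\operatorname{dist}(a,\mathcal E_i)<2\eta$ for some $i$ and some choice of $\Lambda_1,\dots,\Lambda_{i-1}$. There are at most $M_{i-1}^{r(2D+1)}$ such choices. By Lemma 3.3 and $\eta\le M_i^{-1/4}$,
$$|\mathcal B_N|\lesssim\sum_{i=1}^rM_{i-1}^{C_2}M_i^{-1/4}$$
with $C_2=C_2(D)$. We now fix the integer
$$\beta\ge4C_2+8. \tag{4.5}$$
Each term is then at most $N^{-2}$, so $|\mathcal B_N|\le1/N$ for $N$ large.

**Step 4. From approximate to exact resonances.** Let $a\notin\mathcal B_N$. Suppose that, at $z=(\theta,a)$, every $S_i$ contains an $N$-resonant site. This gives $\delta$-resonant balls $\Lambda_1,\dots,\Lambda_r$ of levels $1,\dots,r$. We construct points
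$$z_i\in X_i,\qquad|z_i-z|_\infty\le M_r^{6i}\delta,$$
starting from $z_0=z$. For $i=r$ this contradicts Step 2.

Assume that $z_{i-1}$ has been found. On $\Lambda_i$,
$$|h_i(P_{z_{i-1}})-P_z|\lesssim M_r^4M_r^{6(i-1)}\delta .$$
By (V1), the matrix $\widetilde U_{\Lambda_i}(z_{i-1})$ has an eigenphase of modulus at most $\epsilon:=M_r^{6i-1}\delta$. By (4.4), we have $\epsilon\le\eta$, and the parameter of $z_{i-1}$ is at distance at least $\eta$ from $\mathcal E_i$.

Follow the path of Lemma 3.3 from $z_{i-1}$, in the direction given by Lemma 4.4. By (V2) it reaches a point $z_i\in X_{i-1}\cap Z(\Lambda_i)$ with $|z_i-z_{i-1}|_\infty\le M_i^{1/4}\epsilon$. Hence $|z_i-z|_\infty\le M_r^{6i}\delta\le\eta$. The parameter of $z_i$ is thus at distance at least $\eta$ from $\mathcal E_i$, and $z_i\in X_i$. ∎

### 4.3 Multiscale step

**Lemma 4.5 (Decay across a non-resonant region).** *Let $a$ be $N$-good, let $R\ge2N$, and let $p\ge1$ be an integer. If $\Lambda_{pR}(m)$ contains no $N$-resonant site, then every bounded $u$ satisfies*
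$$|u(m)|\le2N^\mu\|Au\|_{\Lambda_{pR}(m)}+\big(4N^\mu\,\mathfrak t(R/2)+2^{-p}\big)\|u\|_\infty .$$

*Proof.* Let $n\in\Lambda_{kR}(m)$ with $0\le k<p$. Apply (4.3) at $n$ to the restriction $v$ of $u$ to $\Lambda_R(n)$, extended by zero. On $\Lambda_N(n)$ we have $|Av-Au|\le2\mathfrak t(R/2)\|u\|_\infty$. Therefore
$$\|u\|_{\Lambda_{kR}(m)}\le N^\mu\big(\|Au\|_{\Lambda_{pR}(m)}+2\mathfrak t(R/2)\|u\|_\infty\big)+\tfrac12\|u\|_{\Lambda_{(k+1)R}(m)}.$$
Iterate this for $k=0,\dots,p-1$. ∎

**Lemma 4.6 (Multiscale step).** *Let $N$ be large, $N'=N^\chi$, and assume (4.2) with $\varepsilon\le\frac12$. If $a\in\Omega\setminus\mathcal B_N$ is $N$-good, then it is $N'$-good.*

*Proof.* By covariance, assume that $m=0$ is not $N'$-resonant. Choose a shell $S_i$ free of $N$-resonant sites, and write $M=M_i$. Then $N^8\le M$ and $M^2+N\le N'$. Put $F=\|Au\|_{\Lambda_{N'}(0)}$.

For $\frac32M\le|n|\le\frac52M$, use Lemma 4.5 at $n$ with $R=\sqrt M$ and $p=\lfloor\sqrt M/2\rfloor$. Since $\mathfrak t(R/2)\le N^{-2s_1}=N'^{-2\mu}$, we get
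$$|u(n)|\le2N^\mu F+N'^{-\mu}\|u\|_\infty. \tag{4.6}$$

Now apply (3.2) to $\Lambda_{2M}(0)$, which is not $N'^{-\gamma}$-resonant. Sites with $2M<|n'|\le\frac52M$ contribute at most the right side of (4.6), because $2\mathfrak t(0)\le1$. The remaining sites contribute at most $2\mathfrak t(M/2)\|u\|_\infty\le N'^{-\mu}\|u\|_\infty$. Thus
$$|u(0)|\lesssim N'^{\gamma+D/2}\big(N^\mu F+N'^{-\mu}\|u\|_\infty\big).$$
Since $N^\mu\le N'^{\mu/2}$ and $\mu/2=\gamma+D$, this gives (4.3) at scale $N'$ when $N$ is large. ∎

*Proof of Proposition 4.2 concluded.* If $m$ is not $N_0$-resonant, apply (3.2) to $\Lambda=\{m\}$:
$$|u(m)|\le2N_0^\gamma\big(|Au(m)|+2\varepsilon\|u\|_\infty\big).$$
As $4N_0^\gamma\varepsilon\le\frac12$, every parameter is $N_0$-good. For small $\varepsilon$, the scale $N_0$ is large. Set $\mathcal G_0=\Omega\setminus\bigcup_k\mathcal B_{N_k}$ and apply Lemma 4.6 inductively. The excluded measure is at most $\sum_kN_k^{-1}\le2/N_0$. ∎

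## 5. Proof of Theorem 1.1

From now on $\theta$ is determined by $\alpha$ through (3.1), and we speak of resonance at $(\alpha,a)$.

### 5.1 Measure estimates for double resonances

For large $|n|$, let $N(n)$ be the largest scale $N_k$ not exceeding $|n|^{1/2}$. Then $N(n)^\chi>|n|^{1/2}$, so
$$N(n)^{-\gamma}\le|n|^{-5r}. \tag{5.1}$$

**Lemma 5.1 (Near and far resonances do not coexist).** *For almost every $a\in\Omega$ there is $n_0$ with the following property. For all $|n|\ge n_0$ and all $\alpha$, at least one of the balls*
$$\Lambda_{|n|/8}(n),\qquad\Lambda_{5|n|/8}(0)$$
*contains no $N(n)$-resonant site.*

*Proof.* Fix a large $n$, and write $N=N(n)$ and $\delta=N^{-\gamma}$. Let $\Lambda$ and $\Lambda'$ have integer radii at most $N$, with centres in the first and second ball respectively. If both are $\delta$-resonant for some $\alpha$, then at $\alpha=0$ an eigenphase of $U_\Lambda$ and one of $U_{\Lambda'}$ differ by at most $2\delta$ modulo $2\pi$.

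The derivative of the phase (3.1) along $e_\iota$ is $q_0=Q(j+\xi)$ for $\iota=0$, and $q_\iota=\ell_\iota$ for $\iota\ge1$. Choose $\iota$ according to the term that realizes the maximum in the definition of $|n|$. For $|n|$ large, the values of $q_\iota$ on $\Lambda$ and on $\Lambda'$ lie in two intervals at distance at least $1$. All these values are $O(|n|^2)$.

Restrict $a$ to a line parallel to $e_\iota$. By Lemma 3.2, the difference of two eigenphase branches is monotone, with speed between $1$ and $O(|n|^2)$. It lies within $2\delta$ of $2\pi\mathbb Z$ on a set of length $\lesssim|n|^2\delta$.

There are $\lesssim N^{2D}$ pairs of branches and $\lesssim|n|^{2D}N^2$ pairs of balls. By Fubini's theorem and (5.1), the assertion fails for this $n$ on a set of measure
$$\lesssim|n|^{3D+3}\delta\le|n|^{-2D-12}.$$
This is summable over $\mathbb Z^D$, and the Borel–Cantelli lemma applies. ∎

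Define $\mathcal G$ as the set of $a\in\mathcal G_0$ for which Lemma 5.1 holds. Then $|\Omega\setminus\mathcal G|\le2/N_0\le C\kappa^{1/\gamma}$. Fix $a\in\mathcal G$ for the remainder of the paper.

### 5.2 Decay of the spectral kernel

Let $\mathfrak m_{n,n'}$ be the spectral measures of $U$ in the Fourier basis, so that
$$f(U)(n,n')=\int f(e^{i\alpha})\,d\mathfrak m_{n,n'}(\alpha).$$
The measure $\mathfrak m=\sum_n\langle n\rangle^{-2D}\mathfrak m_{n,n}$ is finite and dominates all of them. Let $K_\alpha(n,n')$ be the density of $\mathfrak m_{n,n'}$ with respect to $\mathfrak m$.

For $\mathfrak m$-a.e. $\alpha$, the kernel $K_\alpha$ is Hermitian and positive semidefinite, and $\sum_n\langle n\rangle^{-2D}K_\alpha(n,n)=1$. Hence
$$|K_\alpha(n,n')|\le\langle n\rangle^D\langle n'\rangle^D. \tag{5.2}$$
For $\mathfrak m$-a.e. $\alpha$, every column $\psi=K_\alpha(\cdot,n')$ solves $U\psi=e^{i\alpha}\psi$. Indeed, this identity holds after integration over any Borel set. All sums converge absolutely, by (5.2) and the regularity of $V$. Thus $A\psi=0$.

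**Lemma 5.2 (Off-diagonal decay).** *Let $V\in C^s$ with $s\ge s_0$, and put $b=s-\mu-3D-2$. For $\mathfrak m$-a.e. $\alpha$,*
$$|K_\alpha(n,n')|\lesssim\langle n\rangle^{-b}\qquad\text{whenever }|n|\ge2|n'|,$$
*with a constant independent of $\alpha$.*

*Proof.* By (5.2) we may assume that $|n|$ is large. Put $s'=s-D-1$, so that $\sum_m\langle m\rangle^{s'}|\widehat T(m)|<\infty$. Let $N=N(n)$.

Since $\Lambda_{|n|/8}(n')\subset\Lambda_{5|n|/8}(0)$, Lemma 5.1 shows that $\Lambda_{|n|/8}(m)$ is free of $N$-resonant sites for $m=n$ or for $m=n'$. In the first case let $\psi=K_\alpha(\cdot,n')$. In the second let $\psi=K_\alpha(\cdot,n)$. In both cases $|\psi(m)|=|K_\alpha(n,n')|$ and $A\psi=0$.

Let $u$ be the restriction of $\psi$ to $\Lambda_{2|n|}(0)$, extended by zero. By (5.2),
$$\|u\|_\infty\lesssim|n|^{2D},\qquad\|Au\|_{\Lambda_{|n|/8}(m)}\lesssim|n|^{2D-s'}.$$
Apply Lemma 4.5 with $p=\lceil s'\log_2|n|\rceil$ and $R=|n|/(8p)$. For large $|n|$ we have $R\ge2N$, and we obtain
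$$|\psi(m)|\lesssim N^\mu|n|^{2D}(p/|n|)^{s'}\lesssim|n|^{\mu+2D+1-s'}=|n|^{-b}.\qquad∎$$

### 5.3 Conclusion

By (4.1), we have $b-D\ge s-s_0+1$.

**Pure point spectrum.** For $\mathfrak m$-a.e. $\alpha$, some column of $K_\alpha$ is nonzero, and by Lemma 5.2 it belongs to $\ell^2$. So $e^{i\alpha}$ is an eigenvalue of $U$. There are only countably many eigenvalues. Hence $\mathfrak m$ is atomic, and $U$ has pure point spectrum.

**Sobolev bounds.** Let $f$ be a Borel function with $|f|\le1$. Integrating Lemma 5.2 gives
$$|f(U)(n,n')|\lesssim\langle n\rangle^{-b}\qquad(|n|\ge2|n'|), \tag{5.3}$$
uniformly in $f$.

Let $\Pi_p$ be the projection onto the sites with $2^p\le\langle n\rangle<2^{p+1}$. We always have $\|\Pi_pf(U)\Pi_q\|\le1$. If $p\ge q+2$, then (5.3) and the Hilbert–Schmidt bound give
$$\|\Pi_pf(U)\Pi_q\|\lesssim2^{-p(b-D)}.$$
For $0<\sigma\le s-s_0$ it follows that
$$2^{(p-q)\sigma}\|\Pi_pf(U)\Pi_q\|\lesssim2^{-\min(1,\sigma)|p-q|}.$$
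By Schur's test, $f(U)$ is bounded on $H^\sigma$, uniformly in $f$. The case $\sigma=0$ is immediate. Taking $f(\zeta)=\zeta^k$ proves item 2.

**Eigenfunctions.** Take for $f$ the indicator function of an eigenvalue. The vectors $f(U)\mathbf 1_n$ span a dense subspace of the eigenspace and lie in $H^{s-s_0}$. The Gram–Schmidt process gives item 1. This proves Theorem 1.1. ∎

*Proof of Corollary 1.3.* Let $\psi_k(x;\varphi)$ solve (1.1), with $\psi_0$ independent of $\varphi$. Then $\Psi_k(x,\varphi)=\psi_k(x;\varphi-k\omega)$ satisfies $\Psi_k=U^k\Psi_0$. Sobolev embedding in $\varphi$ and Theorem 1.1 give
$$\sup_\varphi\|\Psi_k(\cdot,\varphi)\|_{H^\sigma}\lesssim\|\Psi_k\|_{H^{\sigma+\nu}}\lesssim\|\psi_0\|_{H^{\sigma+\nu}}.\qquad∎$$

## 6. Analytic kicks

We now prove Theorem 1.2. By assumption $|\widehat T(n)|\lesssim e^{-\varrho|n|}$ for some $\varrho>0$. For $c>0$, put
$$\|u\|_{m,c}=\sup_ne^{-c|n-m|}|u(n)| .$$
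We say that $\mathbf G(N,c)$ holds if
$$|u(m)|\le N^\mu\|Au\|_{\Lambda_N(m)}+\tfrac34\|u\|_{m,c} \tag{6.1}$$
for all $\theta\in\Theta$, all sites $m$ that are not $N$-resonant, and all polynomially bounded $u$. This property persists when $c$ decreases.

**Lemma 6.1 (Maximum principle).** *Assume $\mathbf G(N,c)$. Let $S$ be a finite set with no $N$-resonant site, and let $S^+$ be its closed $N$-neighbourhood. For $m\in S$,*
$$|u(m)|\le4N^\mu\|Au\|_{S^+}+\sup_{n\notin S}e^{-c|n-m|}|u(n)| .$$

*Proof.* Let $g(m)$ denote the last term, defined for all $m$. Then $|u|\le g$ outside $S$, and $e^{-c|n-m|}g(n)\le g(m)$. Put $\Delta=\max_S(|u|-g)_+$. We get $\|u\|_{m,c}\le g(m)+\Delta$. Now (6.1) gives $\Delta\le N^\mu\|Au\|_{S^+}+\frac34\Delta$. ∎

**Lemma 6.2 (Uniform rate).** *There is $c>0$ such that $\mathbf G(N_k,c)$ holds for all large $k$.*

*Proof.* **Initialization.** Let $N=N_{k_0}$ with $k_0$ large, and let $c_{k_0}=1/(100N)\le\varrho/4$. Apply (4.3) to the restriction of $u$ to $\Lambda_{2N}(m)$. Its sup norm is at most $e^{1/50}\|u\|_{m,c_{k_0}}$. The truncation changes $Au$ on $\Lambda_N(m)$ by $\lesssim e^{-\varrho N/4}\|u\|_{m,c_{k_0}}$. This gives $\mathbf G(N_{k_0},c_{k_0})$.

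**Iteration.** Define $c_{k+1}=c_k-N_k^{-2}$. For $k_0$ large, $c_k\ge1/(200N_{k_0})$ for all $k\ge k_0$. Assume $\mathbf G(N_k,c_k)$, and write $N,N',c,c'$ for $N_k,N_{k+1},c_k,c_{k+1}$.

Suppose that $0$ is not $N'$-resonant. Let $S=\{M\le|n|\le M^2\}$ be a free shell given by Proposition 4.3, and set
$$F=\|Au\|_{\Lambda_{N'}(0)},\qquad I=\|u\|_{\Lambda_{2M}(0)},\qquad O=\sup_{|n|>M^2}e^{-c|n|}|u(n)| .$$
For all $|n|>2M$ we have
$$|u(n)|\le4N^\mu F+e^{-cM}I+e^{c|n|}O .$$
This follows from Lemma 6.1 if $n\in S$, and from the definition of $O$ otherwise. Inserting it into (3.2) for $\Lambda_{2M}(0)$ yields
$$I\lesssim N'^{\gamma+D/2}\big(N^\mu F+e^{-cM}I+e^{2cM}O\big).$$
Since $cM\ge N^7/200$, the term containing $I$ can be absorbed. Also $O\le e^{-M^2/N^2}\|u\|_{0,c'}$ and $M\ge N^8$. Hence
$$|u(0)|\le N'^\mu F+\tfrac34\|u\|_{0,c'}.$$
By covariance, $\mathbf G(N',c')$ holds. ∎

*Proof of Theorem 1.2 concluded.* Let $|n|\ge2|n'|$ with $|n|$ large, and choose $m$ and $\psi$ as in the proof of Lemma 5.2. Apply Lemma 6.1 with $S=\Lambda_{|n|/8}(m)$. Since $A\psi=0$, the bound (5.2) gives
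$$|K_\alpha(n,n')|\lesssim e^{-c|n|/10}.$$
After integration, the same bound holds for $f(U)(n,n')$ whenever $|f|\le1$. Take $f(\zeta)=\zeta^k$ for the powers of $U$. Take the indicator of an eigenvalue for the eigenfunctions, and argue as in Section 5.3. ∎

## Appendix A. Semi-algebraic families

We use the following standard facts.

- **(A1)** [1, Chapter 14] Consider a first-order formula with at most $p$ variables, free or quantified, built from at most $B$ polynomials of degree at most $B$. The set it defines has complexity at most $B^{C(p)}$.
- **(A2)** [24, Chapter 4] If $Y$ is a nonempty semi-algebraic set, then $\dim(\overline Y\setminus Y)<\dim Y$.
- **(A3)** [24, Chapter 6] A point can be chosen in each nonempty fibre of a semi-algebraic family by a first-order formula whose form depends only on the dimensions.
- **(A4)** [24, Chapters 3 and 7] Outside finitely many points, a semi-algebraic function of one variable is $C^1$ and locally monotone.

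A subset of a line with complexity $B$ has $O(B^2)$ components. By (A1), the section in (A3) has complexity at most $B^C$, and there are at most $B^C$ exceptional points in (A4). Below, $C$ depends only on $D$ and may change from line to line.

*Proof of Lemma 3.3.* Let $e$ be one of the vectors $\pm e_\iota$. Call $(\theta,a)\in X$ *blocked in the direction $e$* if, for all sufficiently small $\lambda>0$, the set $X$ contains no point $(\tilde\theta,a+\lambda e)$ with $|\tilde\theta-\theta|_\infty\le\rho\lambda$.

Let $\mathcal E_e$ be the projection of these points to $\Omega$, and put $\mathcal E(X,\rho)=\bigcup_e\mathcal E_e$. By (A1), this set has complexity at most $B^C$.

**Item 1.** Fix a line $a_*+\lambda e$. Over its intersection with $\mathcal E_e$, use (A3) to choose blocked points $(\theta(\lambda),a_*+\lambda e)$. After removing at most $B^C$ points, the domain consists of at most $B^C$ open intervals. On each of them, every coordinate of $\theta$ is $C^1$ and monotone. As $\Theta$ is bounded,
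$$\int|\dot\theta|_\infty\,d\lambda\lesssim B^C .$$
The path lies in $X$ and consists of blocked points, so $|\dot\theta|_\infty\ge\rho$ on these intervals. Thus $\mathcal E_e$ meets the line in length $\lesssim B^C/\rho$. Fubini's theorem gives $|\mathcal E(X,\rho)|\lesssim B^C/\rho$.

The $\eta$-neighbourhood is obtained by thickening the set by $\eta$ in each coordinate direction in turn. By (A1), every intermediate set meets each line in at most $B^C$ components. Each thickening therefore adds measure $\lesssim B^C\eta$.

**Item 2.** Let $e=\pm e_\iota$. No point of $X$ over the segment $\{a+\lambda e:0\le\lambda<\eta\}$ is blocked.

Take $(\theta_1,a+\lambda_1e)\in X$ and $0\le\lambda_1<\lambda_2\le\eta$. Consider the set of $\lambda\in[\lambda_1,\lambda_2]$ for which $X$ contains a point $(\tilde\theta,a+\lambda e)$ with
$$|\tilde\theta-\theta_1|_\infty\le\rho(\lambda-\lambda_1).$$
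This set contains $\lambda_1$, and it is closed because $X$ is compact. Its maximum is $\lambda_2$. Otherwise the point over the maximum, being unblocked, would give a larger element.

For any partition of $[0,\eta]$ we can thus build a $\rho$-Lipschitz polygonal path that starts at $\theta$ and has all its vertices in $X$. Let the mesh tend to zero. The Arzelà–Ascoli theorem gives a $\rho$-Lipschitz path, and it lies in $X$ because $X$ is closed. Joining the paths for $e_\iota$ and $-e_\iota$ completes the proof. ∎
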